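\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bd}{\partial}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\G}{\mathcal{G}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Low-area disks and integral Lagrangian packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

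\begin{abstract}
We solve the integral Lagrangian packing problem of Hind and Kerman for
four-dimensional polydisks of width at most $2$, and for the product of two
spheres of areas $2$ and $b$, where $b\ge 2$ is an integer. In the latter case
the largest number of pairwise disjoint integral Lagrangian tori is $2b-3$.
The proof uses disks of least area to reduce the problem to the Floer theory
of the equator in the two-sphere.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines how many pairwise disjoint integral Lagrangian tori fit
into a four-dimensional polydisk of width at most $2$, and into certain ruled
surfaces. The tori are arbitrary: they need not be monotone, nor Hamiltonian
isotopic to product tori. The argument resembles an idea of Tonkonog and Vianna
\cite{TV}: when a gap in the possible areas isolates the holomorphic disks
\emph{of least area}, monotone Floer theory can be applied to non-monotone
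Lagrangians.

\subsection{Challenges in Lagrangian packing}
Every symplectic manifold contains infinitely many disjoint small Lagrangian
tori, so a packing problem for tori requires a choice of scale. A Lagrangian
submanifold $L\subset (X,\omega)$ is called \emph{integral} if $\omega$ takes
integer values on $H_2(X,L;\Z)$.

\begin{question}[Hind and Kerman \cite{HK}]\label{q:HK}
How many pairwise disjoint integral Lagrangian tori does a given compact or
bounded symplectic manifold contain?
\end{question}

Let $D(a)$, $S^2(a)$ and $\Sigma_g(a)$ be the open disk, the sphere and the
closed surface of genus $g$, each of area $a$. Let $P(a,b)=D(a)\times D(b)$.

The known obstructions concern the monotone scale. Hind and Kerman \cite{HK}
proved that every integral torus in $S^2(2)\times S^2(2)$ meets the Clifford
torus. Boustany \cite{Bou} studied del Pezzo surfaces, and Faisal \cite{Fai}
recently proved the corresponding intersection theorem for closed monotone
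toric manifolds of all dimensions. At larger scales the obvious packing by
product tori can be enlarged. This was shown in \cite{HK} for $P(a,b)$ with
$a,b>2$, and by Hicks and Mak \cite{HM} for $a>1$, $b>2$. In particular the
latter polydisks contain three disjoint integral tori.

In another direction, Polterovich and Shelukhin \cite{PS}, building on Mak and
Smith \cite{MS}, bounded the number of disjoint Hamiltonian images of certain
product tori in $S^2\times S^2$ when one factor is small. Such bounds do not
hold for all tori: Schmitz \cite{Sch} found tori in closed four-manifolds with
infinitely many disjoint Hamiltonian images. To our knowledge, it was open
whether the number in Question~\ref{q:HK} is finite for $S^2(2)\times S^2(3)$,
or for any open polydisk containing two integral product tori. We compute it
in the following cases.

\begin{theorem}\label{th:polydisk}
Let $1<a\le 2$ and $b>1$. The maximal number of pairwise disjoint integral
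Lagrangian tori in $P(a,b)$ is $2\lceil b\rceil-3$.
\end{theorem}

When $a\le 1$ there are no integral tori in $P(a,b)$, by Chekanov's bound on
displacement energy \cite{Che}.

\begin{theorem}\label{th:spheres}
Let $b\ge 2$ be an integer. The maximal number of pairwise disjoint integral
Lagrangian tori in $S^2(2)\times S^2(b)$ is $2b-3$.
\end{theorem}

For comparison, $S^2(2)\times S^2(b)$ has only $b-1$ integral toric fibres.

There is also a version over a base of any genus. By an \emph{integral link}
we mean a non-empty finite disjoint union of Lagrangian tori which is integral
as a whole. If $H_1(X;\Z)=0$, this just means that each component is integral,
because every class in $H_2(X,\bigcup L_i)$ is then a sum of classes from the
groups $H_2(X,L_i)$.

\begin{theorem}\label{th:ruled}
Let $b\ge 1$ be an integer. An integral link in $S^2(2)\times\Sigma_g(b)$ has
at most $2b+3g-3$ components. This bound is attained for all $g\ge 0$ and
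$b\ge 3$.
\end{theorem}

\begin{remark}
A pants decomposition of a genus $g$ surface with $b$ holes has $2b+3g-3$
circles, if we include the boundary. Our extremal links have one torus over
each of these circles. When $g>0$, integrality of the separate components is
not enough for a bound: consider products of the equator with parallel
non-separating circles.
\end{remark}

\subsection{Packing obstructions from low-area disks}
Tonkonog and Vianna glue two disks of least area into an annulus, and use an
inequality between areas to control how this annulus can break. A similar
area count applies to the spheres of a ruling. These have area $2$, while the least
positive area relative to an integral link is $1$. So a sphere which comes near
the link must consist of exactly two disks of area $1$, with boundary on the
same component. Inside that sphere, the link looks like an equator, which is a
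monotone Lagrangian. The next definition records this structure, allowing for
a small error.

\begin{definition}\label{def:equatorial}
Let $P$ be a compact connected surface with non-empty boundary. An
\emph{$\varepsilon$-equatorial fibration} over $P$ consists of:
\begin{itemize}
\item a symplectic four-manifold $(Y,\omega)$ and a smooth fibration $Y\to P$
whose fibres are symplectic spheres of area $2$;
\item over each boundary circle $\bd_jP$, a torus $T_j\subset Y$ which is a
circle subbundle and cuts every fibre into two disks of area $1$.
\end{itemize}
We require that $\sum_j\int_{T_j}|\omega|\le\varepsilon$. The surface $P$ is
oriented by the symplectic orientations of $Y$ and of the fibres.
\end{definition}

Let $s$ be a section with boundary on the tori $T_j$. Let $e(s)\in\Z$ be the
Euler number of the vertical tangent bundle along $s$, relative to the tangent
directions of the circles. We call
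$$
\sigma(s)=\int_P s^*\omega-e(s)
$$
the \emph{reduced area} of $s$.

\begin{proposition}\label{prop:fibration}
Let $L\subset X=S^2(2)\times\Sigma_g(b)$ be an integral link with $N$
components. There is $\delta>0$ such that for every $\varepsilon>0$ one can
find a fibration $\pi\colon X\to B$ over a closed oriented surface of genus
$g$, and $N$ disjoint closed annuli in $B$, with the following property. Over
each component $P$ of the complement of the interiors of the annuli, $\pi$ is
an $\varepsilon$-equatorial fibration. Moreover, there are sections $s_P$ with
boundary on its tori, and integers $n_P$, such that
$$
\sigma(s_P)\le n_P-\delta,\qquad \sum_P n_P=b.
$$
\end{proposition}

\begin{remark}
Rulings adapted to Lagrangian tori were constructed by Dimitroglou Rizell,
Goodman and Ivrii \cite{DGI} using neck-stretching, and they are also the main
tool of \cite{HK}. We only need an approximate version. We prove it directly,
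without compactness or gluing theorems for punctured curves.
\end{remark}

The Floer theory of the equator enters through the next statement.

\begin{proposition}\label{prop:area}
Consider an $\varepsilon$-equatorial fibration over a surface of genus $h$ with
$k\ge 1$ boundary circles. Every section $s$ with boundary on the tori satisfies
$$
\sigma(s)\ge -h-\tfrac12\max(k-2,0)-\varepsilon .
$$
\end{proposition}

\subsection{Counting the tori}
The last ingredient is a construction. Fix a point $\infty\in\Sigma_g(b)$, and
regard $D(a)$ as a subset of $S^2(2)$ for $a\le 2$.

\begin{proposition}\label{prop:construction}
Let $m\ge 2$ be an integer, $b>m$ and $1<a\le 2$. Then
$D(a)\times(\Sigma_g(b)\setminus\{\infty\})$ contains an integral link with
$2m+3g-1$ components. If $b$ is an integer, this link is also integral in
$S^2(2)\times\Sigma_g(b)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:ruled}]
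Apply Proposition~\ref{prop:fibration} with $\varepsilon<\delta$. If the region
$P$ has genus $h$ and $k$ boundary circles, Proposition~\ref{prop:area} gives
$$
n_P>-h-\tfrac12\max(k-2,0).
$$
For $k\ge 2$ this says $2n_P>\chi(P)$. For $k=1$ it says $n_P\ge 1-h$. Since
$n_P$ is an integer, in both cases
$$
2n_P\ge\chi(P)+1.
$$
Let $V$ be the number of regions. Summing over them, we get $2b\ge 2-2g+V$.
The graph with a vertex for each region and an edge for each annulus is
connected, and its first Betti number is at most $g$. Hence
$$
N\le V-1+g\le 2b+3g-3.
$$
For $b\ge3$, Proposition~\ref{prop:construction} with $m=b-1$ gives equality.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:polydisk} and~\ref{th:spheres}]
Theorem~\ref{th:spheres} is the case $g=0$ of Theorem~\ref{th:ruled}; for $b=2$
the bound is attained by the Clifford torus.

Embed $P(a,b)$ into $X=S^2(2)\times S^2(\lceil b\rceil)$. A torus which is
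integral in the polydisk is integral in $X$, since any relative class in $X$ is
the sum of a relative class in the polydisk and a class in $H_2(X)$. This gives
the upper bound in Theorem~\ref{th:polydisk}. For $b\le 2$ it is attained by a
product torus. For $b>2$, use Proposition~\ref{prop:construction} with $g=0$
and $m=\lceil b\rceil-1$.
\end{proof}

\subsection{Applications to non-displaceability}
Since $2(b-1)>2b-3$, Theorem~\ref{th:spheres} has the following consequence.

\begin{corollary}\label{cor:link}
Let $b\ge 2$ be an integer. No symplectomorphism of $S^2(2)\times S^2(b)$
displaces an integral link with at least $b-1$ components from itself. In
particular, the union of the $b-1$ integral toric fibres is non-displaceable.
\end{corollary}

\begin{remark}
This union is the product of the equator with $b-1$ parallel circles. Each
component, apart from the middle one when $b$ is even, is displaceable. Links
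of this shape were shown to be non-displaceable in \cite{MS,PS} under the
condition that the polar caps cut off by the parallel circles are larger than
the annuli between them, by more than the area of a hemisphere of the other
factor. For $b\ge 3$, all three of these areas are equal in
Corollary~\ref{cor:link}.
\end{remark}

Applying Theorem~\ref{th:spheres} to $L,\phi(L),\dots,\phi^{2b-3}(L)$ gives
Lagrangian Poincar\'e recurrence with a uniform return time; compare \cite{PS}.

\begin{corollary}
For every integral torus $L\subset S^2(2)\times S^2(b)$ and every
symplectomorphism $\phi$, there is $1\le j\le 2b-3$ with
$\phi^j(L)\cap L\ne\emptyset$.
\end{corollary}

\subsection{Wider polydisks}
For any $a,b>1$, the polydisk $P(a,b)$ contains $\lceil a\rceil-1$ disjoint
polydisks $P(a',b)$ with $1<a'\le 2$. It therefore contains at least
$(\lceil a\rceil-1)(2\lceil b\rceil-3)$ disjoint integral tori. We prove no
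upper bound when $a,b>2$, and we do not know whether the number is finite
there. A sphere of area $3$ may meet the link in circles which are not
equators, and Proposition~\ref{prop:area} does not apply to these.

\subsection*{Structure of the article}
Section~\ref{sec:area} proves Proposition~\ref{prop:area}.
Section~\ref{sec:fibration} contains the low-area argument and proves
Proposition~\ref{prop:fibration}. Section~\ref{sec:construction} proves
Proposition~\ref{prop:construction}.

\section{The area inequality and its discussion}\label{sec:area}

\subsection{The context from monotone Floer theory}
Let $\omega_0$ be the area form of $S^2=S^2(2)$, and let $E\subset S^2$ be the
equator. Let $\G$ be the universal cover of $\Ham(S^2)$. Hamiltonians on $S^2$
have zero mean, and $\iota_{X_H}\omega_0=dH$. The opposite sign convention is
related to this one by the reflection in $E$, so the choice does not affect the
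facts quoted below.

The quantum homology of $E$ over $\Z/2[t^{\pm1}]$, where $\deg t=-2$, is freely
generated by the unit $[E]$ and the point class, and $\pt*\pt=t[E]$; see
\cite{BC}. It has exactly one non-zero class in each degree. Leclercq and
Zapolsky \cite{LZ} associate to each non-zero class $\alpha$ a spectral
invariant $\ell(\alpha;\cdot)\colon\G\to\R$. We use four of its properties:
\begin{itemize}
\item \emph{Triangle inequality:}
$\ell(\alpha*\alpha';\phi\psi)\le\ell(\alpha;\phi)+\ell(\alpha';\psi)$.
\item \emph{Novikov action:} $\ell(t\alpha;\phi)=\ell(\alpha;\phi)-1$, where
$1$ is the area of a hemisphere.
\item \emph{Duality:} $\ell(\pt;\phi^{-1})=-\ell([E];\phi)$.
\item \emph{Lagrangian control:} if $H$ generates $\phi$, then
$\ell([E];\phi)\le\int_0^1\max_E H_\tau\,d\tau$.
\end{itemize}
Define
$$
\nu(\phi)=\min\bigl(\ell([E];\phi),\ \ell(\pt;\phi)+\tfrac12\bigr).
$$
Part (ii) of the next lemma is a form of the bound of Kislev and Shelukhin
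\cite{KS} on the spectral distance between equators.

\begin{lemma}\label{lem:nu}
For all $\phi,\psi\in\G$:
\begin{enumerate}
\item[(i)] $\nu(\phi\psi)\le\nu(\phi)+\nu(\psi)$, and $\nu(1)\ge0$;
\item[(ii)] $\nu(\phi)+\nu(\phi^{-1})\le\frac12$;
\item[(iii)] $\nu(\psi\phi\psi^{-1})\le\nu(\phi)+\frac12$, and
$\nu([\phi,\psi])\le 1$;
\item[(iv)] if $\psi$ is conjugate to $\phi^{-1}$, then
$\nu(\phi)+\nu(\psi)\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If the minimum defining $\nu(\phi)$ or $\nu(\psi)$ is attained by $[E]$, then
subadditivity is immediate from the triangle inequality. If both minima are
attained by $\pt$, we use $\pt*\pt=t[E]$:
$$
\ell([E];\phi\psi)=\ell(t[E];\phi\psi)+1
\le\bigl(\ell(\pt;\phi)+\tfrac12\bigr)+\bigl(\ell(\pt;\psi)+\tfrac12\bigr).
$$
Taking $\phi=\psi=1$ gives $\nu(1)\ge 0$. By duality,
$$
\nu(\phi)+\nu(\phi^{-1})\le\ell([E];\phi)+\ell(\pt;\phi^{-1})+\tfrac12=\tfrac12 .
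$$
This proves (i) and (ii), and (iii) follows from them. In (iv), the product of
$\psi^n$ with a conjugate of $\phi^n$ is $1$. Hence
$0\le n\nu(\psi)+n\nu(\phi)+\frac12$ for all $n\ge1$.
\end{proof}

\begin{remark}
The value $\frac12$ in (ii) is what makes the packing number finite. If it were
replaced by $1$, the resulting inequalities would allow a decomposition of the
base into $N$ disks with $n_P=1$ and one planar region with $n_P=b-N$, for
every $N$ and every $b\ge3$.
\end{remark}

\subsection{Curvature and holonomy}
We recall how the area of the base controls the holonomy of a symplectic
fibration. This goes back to Polterovich \cite{Pol}; Entov \cite{Ent} applied
it to products of commutators.

Let $\omega$ be a closed two-form on $P\times S^2$ which restricts to
$\omega_0$ on the fibres. Since $H^1(S^2)=0$, we can write
\begin{equation}\label{eq:coupling}
\omega=\omega_0+dK+\beta,
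\end{equation}
where $K$ is a one-form on $P$ with values in functions of zero mean on $S^2$,
and $\beta$ is a two-form on $P$. Parallel transport along a path $\gamma$ is
generated by the Hamiltonian $K(\dot\gamma)$, and so defines an element of
$\G$. In oriented local coordinates write $K=F\,dp+G\,dq$ and
$\beta=\beta_{pq}\,dp\wedge dq$. The value of $\omega$ on the horizontal lifts
$\bd_p+X_F$ and $\bd_q+X_G$ is
\begin{equation}\label{eq:curvature}
\beta_{pq}+\bd_pG-\bd_qF-\omega_0(X_F,X_G).
\end{equation}
Thus $\omega^2>0$ if and only if \eqref{eq:curvature} is positive. The
fibrewise mean of \eqref{eq:curvature} is $\beta_{pq}$, so $\beta$ does not
depend on the fibrewise symplectic trivialisation.

\begin{lemma}\label{lem:holonomy}
Suppose that $\omega^2>0$, and that $P$ has genus $h$ and $k\ge1$ boundary
circles. Let $\phi_1,\dots,\phi_k\in\G$ be the holonomies along these circles,
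with the boundary orientation. Then
\begin{equation}\label{eq:relation}
\psi\, c_1\cdots c_h\,\phi_1\,\phi_2'\cdots\phi_k'=1,
\end{equation}
where the $c_i$ are commutators, $\phi_j'$ is conjugate to $\phi_j$, and
$\nu(\psi)\le\int_P\beta$.
\end{lemma}

\begin{proof}
Cut $P$ along arcs into a polygon. Parametrise the polygon by a smooth map from
the unit disk with non-negative Jacobian, and pull back $\omega$. The holonomy
$\phi\in\G$ around the disk is a product of $h$ commutators and of conjugates
of $\phi_1,\dots,\phi_k$. These factors can be put in any order at the cost of
conjugating them.

Now trivialise the bundle over the disk by parallel transport along the radii.
This changes $\phi$ by a conjugation in $\G$, because the disk is contractible.
In polar coordinates $(p,q)\in[0,1]\times\R/\Z$ we have $F=0$ and $G|_{p=0}=0$.
Since \eqref{eq:curvature} is non-negative,
$$
G|_{p=1}\ge-\int_0^1\beta_{pq}\,dp .
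$$
So every conjugate $\psi$ of $\phi^{-1}$ is generated by a Hamiltonian $H$ with
$\int_0^1\max_{S^2}H_q\,dq\le\int_P\beta$. By Lagrangian control,
$\nu(\psi)\le\int_P\beta$. Finally, conjugate the relation $\phi^{-1}\phi=1$ so
that the conjugate of $\phi_1$ appearing in it is $\phi_1$ itself.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:area}}
By Moser's argument, $Y\to P$ has structure group $\Ham(S^2)\simeq SO(3)$. This
group acts transitively on oriented circles which bisect the area, with
connected stabiliser. So over each boundary circle there is a trivialisation
in which $T_j=\bd_jP\times E$. The obstruction to extending these
trivialisations over $P$ lies in $\pi_1(SO(3))=\Z/2$. If it is non-zero, we
remove it by composing one of them with the loop of rotations preserving $E$.
We may therefore assume that $Y=P\times S^2$, that $T_j=\bd_jP\times E$, and
that $\omega$ has the form \eqref{eq:coupling}.

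The section $s$ is the graph of a map $v\colon(P,\bd P)\to(S^2,E)$. The group
$H_2(S^2,E)$ is generated by the two hemispheres, and each has area $1$ and
relative Euler number $1$. Hence $\int v^*\omega_0=e(s)$. Parametrise $\bd_jP$
by $\tau\in\R/\Z$, and put $K_\tau=K(\bd_\tau)$. By Stokes' formula,
$$
\sigma(s)=\int_P\beta+\sum_{j=1}^k a_j,\qquad
a_j=\int_{\bd_jP}K_\tau(v(\tau))\,d\tau .
$$
The restriction of $\omega$ to $T_j$ is $d(K_\tau|_E)\wedge d\tau$. Therefore
the oscillation of $K_\tau|_E$, integrated over $\tau$, is at most
$\varepsilon_j=\int_{T_j}|\omega|$. Lagrangian control gives
$\nu(\phi_j)\le a_j+\varepsilon_j$. With $\psi$ as in Lemma~\ref{lem:holonomy},
we obtain
\begin{equation}\label{eq:sigma_nu}
\nu(\psi)+\sum_{j=1}^k\nu(\phi_j)\le\sigma(s)+\varepsilon .
\end{equation}

If $k=1$, apply $\nu$ to \eqref{eq:relation}. Lemma~\ref{lem:nu}(i,\,iii) gives
$0\le\nu(\psi)+h+\nu(\phi_1)$.

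If $k\ge2$, the product of all factors in \eqref{eq:relation} but the last is
conjugate to $\phi_k^{-1}$. Lemma~\ref{lem:nu}(i,\,iii,\,iv) gives
$$
0\le\nu(\psi\, c_1\cdots c_h\,\phi_1\phi_2'\cdots\phi_{k-1}')+\nu(\phi_k)
\le\nu(\psi)+h+\frac{k-2}{2}+\sum_{j=1}^k\nu(\phi_j).
$$
In both cases the proposition follows from \eqref{eq:sigma_nu}.\qed

\section{Integral links are almost fibred by equators}\label{sec:fibration}

Throughout this section, $L=L_1\sqcup\dots\sqcup L_N$ is an integral link in
$X=S^2(2)\times\Sigma_g(b)$.

\subsection{Definition of the ruling}
Fix a small $\kappa>0$ and a smooth function $\rho\colon[0,\infty)\to[0,20\kappa)$
with $\rho'>0$ and $\rho(r)=\kappa r$ for $r\le 10$. By Weinstein's theorem,
the tori $L_i$ have disjoint open neighbourhoods
$$
U_i\cong\C^2/\Z^2=\{x+iy:\ x\in\R^2/\Z^2,\ y\in\R^2\}
$$
in which $L_i=\{y=0\}$ and
\begin{equation}\label{eq:tube}
\omega=dx_1\wedge d\xi_1+dx_2\wedge d\xi_2,\qquad \xi=\rho(|y|)\,y/|y| .
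\end{equation}
The derivative of $y\mapsto\xi$ is symmetric, with eigenvalues $\rho'(|y|)$ and
$\rho(|y|)/|y|$. So the standard complex structure on $\C^2/\Z^2$ is compatible
with $\omega$. Let $U(r)\subset X$ be the union over all $i$ of the sets
$\{|y|\le r\}\subset U_i$.

For large $R$, choose a compatible almost complex structure $J$ which is
standard on $U(R+1)$ and generic elsewhere. Below, $C$ denotes constants which
depend only on $\kappa$, and $o(1)$ denotes quantities which tend to zero as
$R\to\infty$, uniformly in all other choices. All statements are for $R$
sufficiently large.

The $J$-holomorphic spheres in the class $[S^2(2)\times\pt]$ cannot bubble. If
$g>0$, this is because the class generates $\pi_2(X)$. Suppose $g=0$. A
non-constant sphere cannot lie in $U(R+1)$, where $\omega$ is exact, so all
simple spheres are regular. They have positive even Chern number, whereas our
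class has Chern number $2$. By the theorem of Gromov and McDuff \cite{Gr,McD},
the spheres in this class are therefore embedded, and they are the fibres of a
smooth fibration $\pi\colon X\to B$ over a closed oriented surface of genus $g$.

We will use the following modifications of $\omega$. Let $\tilde\rho$ be smooth,
non-decreasing, linear near $0$, and equal to $\rho$ on $[R+1,\infty)$.
Replacing $\rho$ by $\tilde\rho$ in \eqref{eq:tube} gives a closed form
$\tilde\omega$ on $X$. It is non-negative on $J$-complex lines, and it has the
same class as $\omega$ in $H^2(X,L;\R)$. Taking $\tilde\rho(r)=\kappa r/R$ for
$r\le R$, we see that every fibre $S$ of $\pi$ satisfies
\begin{equation}\label{eq:euclid}
\text{Euclidean area of } S\cap U(R)\ \le\ 2R/\kappa .
\end{equation}

\subsection{Holomorphic spheres near the link}
The next lemma is the low-area argument.

\begin{lemma}\label{lem:annulus}
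Let $S$ be a fibre which meets $U(10)$, and let $r\in(R/4,R)$ be a regular
value of $|y|$ on $S$. Exactly one component $A_r$ of $S\cap U(r)$ meets
$U(10)$. It is an annulus, and its core is non-zero in $H_1(U_i)=\Z^2$.
\end{lemma}

\begin{proof}
The circles $S\cap\{|y|=r\}$ cut $S$ into inner pieces, which lie in $U(r)$,
and outer pieces. Choose $\tilde\rho$ to vanish on $[0,r]$ and to have positive
derivative on $(r,\infty)$. An outer piece defines a class in
$H_2(X,U(r))=H_2(X,L)$, and the area of this class is the integral of
$\tilde\omega$ over the piece. This integral is positive, and it is an integer.
The sum over all outer pieces is $2$, so there are at most two of them.

Since $S$ is a sphere, the adjacency graph of the pieces is a tree. If the
inner pieces have $k_1,k_2,\dots$ boundary circles, then the number of outer
pieces is $1+\sum(k_j-1)$. Hence all inner pieces are disks, except for at
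most one annulus.

Suppose an inner piece meets $U(10)$ and lifts to $\C^2$. The lift is a
holomorphic curve through the centre of a ball of radius $r-10$, with boundary
outside the open ball. By Lelong's inequality its area is at least
$\pi(r-10)^2$. This contradicts \eqref{eq:euclid} for large $R$. So a piece
meeting $U(10)$ is the exceptional annulus, and its core is non-zero in $\Z^2$.
\end{proof}

\begin{lemma}\label{lem:cylinder}
Let $S$ be a fibre which meets $U(10)$. There are a compact cylinder
$Z\subset\C/\Z$, bounded by two horizontal circles, and a holomorphic embedding
$u\colon Z\to S\cap U_i$ whose image contains $S\cap U(10)$ in its interior.
On the universal covers,
$$
u(\tau)=\gamma\tau+\mathrm{const}+o(1),\qquad u'(\tau)=\gamma+o(1),
$$
where $\gamma\in\Z^2$ and $0<|\gamma|\le C$.
\end{lemma}

\begin{proof}
Choose regular values $r'\in(R/4,R/3)$ and $r\in(R/2,R)$. By
Lemma~\ref{lem:annulus}, $A_{r'}$ is an essential subannulus of $A_r$. Identify
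$A_r$ conformally with a horizontal cylinder in $\C/\Z$. Let $u$ be its
inclusion into $U_i$, and let $\gamma\neq 0$ be the class of its core. By
\eqref{eq:euclid}, $\int|u'|^2\le 2R/\kappa$.

We first show that $A_{r'}$ is far from $\bd A_r$. Let $d$ be its distance from
one boundary circle. Let $W\subset A_r$ be the set of points within distance
$d+1$ of that circle. For $t\in[0,1]$, let $I_t$ be the segment
$\{\Re\tau=t\}\cap W$. If $A_{r'}\subset W$, then $A_{r'}$ meets every $I_t$,
being essential. Otherwise it meets the horizontal circle $O_t$ at depth $d+t$
for every $t$, being connected. So $|y|$ drops from $r$ to $r'$ along $I_t$ in
the first case, and along $I_t\cup O_t$ in the second. Integrating over $t$, we
get
$$
R/6\le 2\int_W|u'|\le 2\sqrt{(d+1)\cdot 2R/\kappa}.
$$
Hence $d\ge\kappa R/300$ for large $R$. Let $Z$ be the set of points at
distance at least $\kappa R/300$ from $\bd A_r$. It contains $A_{r'}$.

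Expand $u'(\tau)=\gamma+\sum_{n\ne0}a_ne^{2\pi in\tau}$. The terms are
orthogonal in $L^2(A_r)$, so each has squared norm at most $2R/\kappa$. For the
constant term, this shows that $|\gamma|\le C$ and that the height of $A_r$ is
at most $2R/\kappa$. For the other terms it shows that, on $Z$,
$$
|a_ne^{2\pi in\tau}|\le C\sqrt{|n|R}\;e^{-2\pi|n|\kappa R/300}.
$$
So $u'-\gamma$ is exponentially small in $R$ on $Z$. Integrating gives the
estimate for the periodic function $u(\tau)-\gamma\tau$.
\end{proof}

\subsection{The ruling in coordinates}
Fix $i$. By Lemma~\ref{lem:cylinder}, at each point of $U_i\cap U(10)$ the
tangent line to the fibre is within $o(1)$ of one of finitely many lines
$\C\gamma$. By continuity, this line is the same at all points. Rotate $\R^2$
so that it becomes the first coordinate axis, and denote the resulting complex
coordinates by $(z,w)$. The lattice is now generated by
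$$
(\lambda,0)\quad\text{and}\quad(\theta,1/\lambda),\qquad
1\le\lambda\le C,\quad 0\le\theta<\lambda .
$$
On $U_i\cap U(10)$, the form $\omega$ is still $\kappa$ times the standard one.
Put $z(c)=\theta\lambda\Re c$. The map $c\mapsto(z(c),c)$ defines an embedded
annulus
$$
\mathbb A_i=\{|\Im c|<3\}/\lambda^{-1}\Z\subset U_i .
$$
It is positively transverse to the fibres, and it meets $L_i$ along
$\{\Im c=0\}$.

\begin{lemma}\label{lem:graphs}
The fibre through $(z(c),c)\in\mathbb A_i$ contains a graph
$\{w=f(z,c),\ |\Im z|<3\}$. The function $f$ is smooth, holomorphic in $z$, and
satisfies
$$
f(z(c),c)=c,\quad f=c+o(1),\quad \bd_zf=o(1),\quad f(z+\lambda,c)=f(z,c).
$$
The projection $\pi$ embeds $\mathbb A_1\sqcup\dots\sqcup\mathbb A_N$ into $B$.
\end{lemma}

\begin{proof}
We work in $\C^2$, with the lift of $u$ through $(z(c),c)$. We have
$\gamma=(\pm k\lambda,0)$ for an integer $1\le k=k(c)\le C$. The function
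$z\circ u$ has derivative $\pm k\lambda+o(1)$ on a convex strip, so it is
injective, while $w\circ u=c+o(1)$. The boundary of the strip is mapped outside
$U(10)$, hence into $\{|\Im z|>3\}$. This gives the graph and the first three
formulas. Smoothness in $c$ follows from that of $\pi$. Each graph meets the
plane $\{z=z(w)\}$ exactly once, because $w\mapsto f(z(w),c)$ is a contraction.

We claim that $k=1$; the argument is the usual proof of Newman's theorem
\cite{New}. For $|\Im c|<2$, define $\Phi(c)$ by
$f(z+\lambda,c)=f(z,\Phi(c))$. This is a holonomy map of the foliation, so it
is an orientation-preserving local diffeomorphism, and $\Phi(c)=c+o(1)$. Since
$u$ is an embedding, $c$ has minimal period $k(c)$ under $\Phi$. The projection
$\pi|_{\mathbb A_i}$ is a $\Phi$-invariant local diffeomorphism, so
$\Phi^{k(c)}$ is the identity near $c$. It follows that $k(c)$ is locally
constant, hence constant.

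The map $\frac1k\sum_{j=0}^{k-1}\Phi^j$ is $\Phi$-invariant and within $o(1)$
of the identity. The preimage of a regular value near $0$ therefore has signed
count $1$. It is also a union of $\Phi$-orbits, each consisting of $k$ points
of the same sign. So $k=1$, which is the fourth formula.

The graph is now invariant under $(\lambda,0)$, and the plane $\{z=z(w)\}$ is
invariant under $(\theta,1/\lambda)$. So their images in $U_i$ meet exactly
once. By Lemma~\ref{lem:cylinder}, the fibre has no other points on any of the
annuli $\mathbb A_j$. This proves the last assertion.
\end{proof}

\subsection{Tori made of equators}
The circle $\{\Im z=0\}$ on the graph of $f(\cdot,c)$ is a core of the annulus
$A_r$. It cuts the fibre into two disks, each containing one outer piece. So
both disks represent classes of area $1$ in $H_2(X,U(r))=H_2(X,L)$. Their
actual areas differ from $1$ by $\pm\kappa\oint y\cdot dx=o(1)$, since
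$\Im z=0$ and $\bd_zf=o(1)$ on the circle. As the level $\Im z$ varies, these
areas change at rate at least $\kappa\lambda$. Hence there is a smooth function
$\eta(c)=o(1)$ such that the circle $\{\Im z=\eta(c)\}$ bisects the area of the
fibre.

Write $c=p+iq$. Let $T(q)$ be the torus swept out by these circles as $p$
varies. It is parametrised by
\begin{equation}\label{eq:torus}
(x,p)\mapsto\bigl(x+i\eta(c),\ f(x+i\eta(c),c)\bigr).
\end{equation}
Let $\ell_q\subset T(q)$ be the loop given by $x=z(c)$.

So far we have no control on the derivatives of $f$ in $c$. We obtain enough of
it from the observation behind the $\lambda$-lemma of Ma\~n\'e, Sad and
Sullivan \cite{MSS}.

\begin{lemma}\label{lem:tori}
There are $q^+\in[1,2]$ and $q^-\in[-2,-1]$ such that
$\int_{T(q^\pm)}|\omega|=o(1)$, and the loops $\ell_{q^\pm}$ have Euclidean
length at most $C$.
\end{lemma}

\begin{proof}
For fixed $z$, the map $c\mapsto f(z,c)$ is a holonomy map. It is injective
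and has positive Jacobian. So $\mu=\bd_{\bar c}f/\bd_cf$ satisfies $|\mu|<1$.
For fixed $c$, the function $\mu$ is holomorphic and $\lambda$-periodic in $z$
on the strip $\{|\Im z|<3\}$. Differentiating $f(z(c),c)=c$ shows that
$\mu=o(1)$ at the real point $z(c)$. By the Schwarz--Pick lemma, $|\mu|$ is
bounded away from $1$ on $\{|\Im z|\le1\}$. Thus
$$
|\bd_pf|^2\le C\det D_cf\qquad\text{for }|\Im z|\le1 .
$$
Let $Q=\{0\le p\le1/\lambda,\ |q|\le2\}$. The image of $Q$ under $f(z,\cdot)$
is within $o(1)$ of $Q$. Hence $\int_Q|\bd_pf(z,c)|^2\,dp\,dq\le C$ for every
$z$ with $|\Im z|\le 1$. Put
$$
M(c)=\max_{|\Im z|\le1/2}|\bd_pf(z,c)| .
$$
Since $\bd_pf$ is holomorphic and $\lambda$-periodic in $z$, the mean value
inequality gives $\int_QM^2\le C$. So we can choose $q^\pm$ in the stated
intervals with $\int_0^{1/\lambda}M(p+iq^\pm)\,dp\le C$.

In the parametrisation \eqref{eq:torus},
$$
\omega(\bd_x,\bd_p)=\kappa\,(1+|\bd_zf|^2)\,\bd_p\eta
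+\kappa\Im\bigl(\overline{\bd_zf}\,\bd_pf\bigr).
$$
The integral of this expression over $x\in[0,\lambda]$ vanishes, because all
the circles bound disks of the same area in their fibres. The second term is at
most $o(1)M(c)$ in absolute value, so $|\bd_p\eta|\le o(1)M(c)$ as well. Both
claims follow by integrating over $p$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:fibration}}
By Lemma~\ref{lem:graphs}, we can use $c$ as a coordinate on each of the
disjoint annuli $\pi(\mathbb A_i)\subset B$. The annuli required by the
proposition are $\{q^-\le\Im c\le q^+\}$, one for each $i$. Over their boundary
circles we take the tori $T(q^\pm)$. By Lemma~\ref{lem:tori}, $\pi$ is an
$\varepsilon$-equatorial fibration over every complementary region $P$, once
$R$ is large.

The sets $\mathbb A_i\cap\{|\Im c|\le 5/2\}$ form a section of $\pi$ over a
part of $B$. Since the fibre is simply connected, this extends to a section $s$
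over all of $B$. Its class is $[\pt\times\Sigma_g]+d\,[S^2(2)\times\pt]$ for some
$d\in\Z$. So its area is $b+2d$, and the vertical bundle along it has Euler
number $[s]\cdot[s]=2d$.

Cut $B$ along the circles $\{\Im c=0\}$, and let $\hat P$ be the piece
containing $P$. The boundary of $s|_{\hat P}$ lies on $L$, so its area is an
integer. Along the annuli $\mathbb A_i$, the vertical bundle is framed by the
vector $(1,\bd_zf)$. Let $e_P$ be its Euler number over $\hat P$ relative to
this framing, and put
$$
n_P=\int_{\hat P}s^*\omega-e_P\in\Z .
$$
Then $\sum_Pn_P=(b+2d)-2d=b$.

On $\pi(\mathbb A_i)\cap\{|\Im c|\le 5/2\}$ we have
$s^*\omega=\kappa\,dp\wedge dq$, because $z(c)$ is real. The region $P$ is
obtained from $\hat P$ by removing at least one collar, and each collar has area
$\kappa|q^\pm|/\lambda$. This is at least $2\delta$ for some $\delta>0$ which
depends only on $\kappa$.

Finally, slide the boundary of $s|_P$ along the graphs, from $z=z(c)$ to
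$z=z(c)+i\eta(c)$. This gives a section $s_P$ whose boundary consists of loops
$\ell_{q^\pm}\subset T(q^\pm)$. The vector $(1,\bd_zf)$ is tangent to the
bisecting circles, so $e(s_P)=e_P$. The old and new boundary loops are within
$o(1)$ of each other and have length at most $C$. By Stokes' formula the area
changes by $o(1)$. Hence
$$
\sigma(s_P)\le n_P-2\delta+o(1)\le n_P-\delta
$$
for large $R$.\qed

\section{The bound is attained over a pants decomposition}\label{sec:construction}

We place one product torus over each circle of a pants decomposition whose
pants are very thin. The areas of the pants spoil integrality, and we correct
them by a small deformation of the symplectic form. The existence of three
tori, which is the case $g=0$, $m=2$, is due to Hicks and Mak \cite{HM}.

\subsection{Definition of the tori}
Let $\Sigma$ be the closed oriented surface of genus $g$. Choose disjoint
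closed disks $D_0,\dots,D_m\subset\Sigma$, with $\infty$ in the interior of
$D_0$. Let $\Sigma'$ be the complement of their interiors. A pants
decomposition of $\Sigma'$ has $n=2m+3g-1$ circles $\Gamma_1,\dots,\Gamma_n$,
including the boundary circles.

\begin{lemma}\label{lem:pants}
For $m\ge2$, the decomposition can be chosen so that any two of the circles
$\Gamma_j$ are linearly independent in $H_1(\Sigma';\R)$.
\end{lemma}

\begin{proof}
Consider the graph with one vertex for each pair of pants, a single further
vertex for all the disks together, and one edge for each circle. It suffices
that this graph stay connected after removing any two edges. Indeed, for
$j\ne j'$ there is then a cycle which uses the $j$-th edge once and avoids the
$j'$-th. It gives a class in $H_1(\Sigma',\bd\Sigma')$ which meets $\Gamma_j$
once and misses $\Gamma_{j'}$.

If $g=0$, any decomposition works: a non-empty set of pants spans a forest of
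trivalent vertices, so at least three edges leave it. To raise the genus by
one, subdivide two distinct edges and join the two new vertices by an edge. A
cut which separates some of the old vertices from the others still has at
least three edges. Any other cut has three or four.
\end{proof}

Fix such a decomposition, and parametrise each $\Gamma_j$ by $t_j\in\R/\Z$.
Since $a>1$, we can choose round circles $E_1,\dots,E_n\subset D(a)$, each
enclosing area $1$, so that no three of them have a common point. The tori
$$
L_j=E_j\times\Gamma_j\subset D(a)\times\Sigma
$$
are pairwise disjoint, because the circles $\Gamma_j$ are.

\subsection{Proof of Proposition~\ref{prop:construction}}
Choose a one-form $\alpha$ on $\Sigma\setminus\{\infty\}$ such that $d\alpha$
has integral $-1$ over every pair of pants and vanishes on $D_1,\dots,D_m$. Put
$c_j=\oint_{\Gamma_j}\alpha$. There is a compactly supported smooth map
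$v\colon D(a)\to H^1(\Sigma';\R)$ such that
\begin{equation}\label{eq:interpolation}
\langle v(x),[\Gamma_j]\rangle=c_j\qquad\text{for all }x\in E_j .
\end{equation}
Indeed, a small neighbourhood of any point meets at most two of the circles
$E_j$. By Lemma~\ref{lem:pants}, the equations \eqref{eq:interpolation} have a
constant solution there. These local solutions are combined by a partition of
unity.

Next, represent a basis of $H^1(\Sigma';\R)$ by closed one-forms defined near
$\Sigma'$. After adding exact forms, we may assume that their restrictions to
each $\Gamma_j$ are constant multiples of $dt_j$. Cut them off inside the disks
$D_i$, away from $\infty$. We obtain a linear map
$\Theta\colon H^1(\Sigma';\R)\to\Omega^1(\Sigma)$. All the forms $d\Theta(\cdot)$
are supported in a fixed compact set $W$ in the interiors of the disks. Let $K$
be the one-form on $D(a)\times\Sigma$ which equals $\Theta(v(x))$ on
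$\{x\}\times\Sigma$ and vanishes in the $D(a)$-directions. It has compact
support in $D(a)\times(\Sigma\setminus\{\infty\})$, and by
\eqref{eq:interpolation},
\begin{equation}\label{eq:K_on_L}
K|_{L_j}=c_j\,dt_j .
\end{equation}

Let $\beta_1$ be an area form on $\Sigma$ which gives area $1$ to every disk
$D_i$ and to every pair of pants. Let $\chi_i\ge0$ be a two-form of integral
$1$ which is supported in the interior of $D_i$ and is positive on $W\cap D_i$.
There are $m+2g-1$ pairs of pants. For small $\epsilon>0$, put
$$
\beta=\epsilon\beta_1+(1-\epsilon)\sum_{i=1}^m\chi_i
+\bigl(b-m-(m+2g)\epsilon\bigr)\chi_0 .
$$
This is an area form of total area $b$, so $(\Sigma,\beta)\cong\Sigma_g(b)$.
The disks $D_1,\dots,D_m$ have area $1$, and each pair of pants has area
$\epsilon$.

Let $\omega_0$ be the area form of $D(a)$, and consider
$$
\Omega_\tau=\omega_0+\beta+\tau\epsilon\,dK,\qquad\tau\in[0,1].
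$$
By the local formula \eqref{eq:curvature}, this form is symplectic provided that
$$
\beta+\tau\epsilon\,d\Theta(v(x))+O(\epsilon^2)>0\qquad\text{for all }x\in D(a).
$$
Outside $W$, the middle term vanishes and $\beta\ge\epsilon\beta_1$. On $W$,
the form $\beta$ has a positive lower bound independent of $\epsilon$. So all
$\Omega_\tau$ are symplectic when $\epsilon$ is small. By Moser's theorem,
$\Omega_1$ is taken to the product form $\Omega_0$ by a diffeomorphism with
compact support in $D(a)\times(\Sigma\setminus\{\infty\})$. By
\eqref{eq:K_on_L}, the tori $L_j$ are Lagrangian for $\Omega_1$.

It remains to check that their union is integral for $\Omega_1$. Let $Z$ be an
integral two-chain with boundary on $\bigcup L_j$. Its projection to the first
factor has integer area, because each $E_j$ bounds a disk of area $1$ and
$S^2(2)$ has area $2$. Its projection to $\Sigma$ is homologous, relative to
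$\bigcup\Gamma_j$, to an integer combination of the regions $P$ cut out by the
circles. By \eqref{eq:K_on_L} and Stokes' formula,
$\int_Z(\beta+\epsilon\,dK)$ is the same combination of the numbers
$$
\int_P\beta+\epsilon\oint_{\bd P}\alpha .
$$
This number is $0$ for a pair of pants, and $1$ for $D_1,\dots,D_m$. The sum
over all regions is $b$, so for $D_0$ it is $b-m$. The region $D_0$ does not
occur if $Z$ avoids the fibre over $\infty$, and it contributes an integer if
$b$ is an integer. This proves both assertions.\qed

\end{document}
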